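\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\FC}{\mathcal{FC}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\Li}{L_2^{\uparrow}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Wasserstein dynamics and convex minorants]{The Corrected Dean--Kawasaki Equation as a Vanishing Viscosity Limit, and the Convex Minorant of the Brownian Sheet}
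\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a viscous term makes the one-dimensional Dean--Kawasaki equation with space-time white noise pathwise well posed. As the viscosity vanishes, its solutions converge for every realization of the noise, without counterterms. The limit is purely atomic and solves the corrected equation of Konarovskyi and von Renesse, so the singular correction is produced by the limit. In the free case the quantile function of the limit is the slope of the convex minorant of a shifted Brownian sheet. This gives a strong solution for every initial law with a finite first moment. It is Lipschitz in the initial law, satisfies Varadhan's formula, and has an explicit reversible measure under confinement. Convex minorants also exhibit the equilibrium measures of the coalescing-fragmentating Wasserstein dynamics as limits of images of log-concave measures. We deduce the sharp spectral gap of that dynamics in a convex potential.
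\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Motivation}
The Dean--Kawasaki equation
\[
d\mu_t=\beta\Delta\mu_t\,dt+\operatorname{div}(\sqrt{\mu_t}\,dW_t)
\]
describes random motion of mass with an intensity dictated by the quadratic Wasserstein metric. With space-time white noise it is almost never solvable. For $\beta>0$ its only martingale solutions are finite systems of independent particles \cite{KLR}, and for $\beta=0$ there are none \cite{DSK}. Konarovskyi and von Renesse discovered that on the real line solutions appear once a singular term is added:
\begin{equation}\label{DK}
d\mu_t=\Gamma(\mu_t)\,dt+\operatorname{div}(\sqrt{\mu_t}\,dW_t),\qquad
\Gamma(\mu)=\frac12\sum_{x\in\supp\mu}\delta_x''.
\end{equation}
They constructed a coalescing solution in \cite{KR19}. In \cite{KR24} they constructed a family of reversible solutions, the coalescing-fragmentating Wasserstein dynamics (CFWD). A particle construction of the CFWD is given in \cite{Kon}. Solutions whose atoms keep their masses are studied in \cite{DS}.

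These works raise three questions.

First, where does $\Gamma$ come from? Equation \eqref{DK} has many solutions, so one would like a regularization of the uncorrected equation whose limit produces $\Gamma$ and selects one of them. The well-posed models with correlated noise \cite{FG}, or with a Laplacian acting on the quantile function \cite{DH,DL}, keep the regularization in place. Marx \cite{Marx} approximates the coalescing solution by smooth flows, in law and along subsequences.

Second, is there a solution for every initial law which is a function of the noise and depends continuously on the data? The constructions in \cite{KR19,KR24,Kon} give weak solutions, and the one in \cite{KR24} excludes an unknown set of initial states.

Third, how fast does the CFWD relax in a confining potential? Spectral gap estimates are known for sticky-reflected Brownian motion in smooth finite-dimensional domains \cite{KMR} and for the entropic Wasserstein diffusion \cite{DoS}. To our knowledge none is known for the CFWD.

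We answer the three questions with one tool, the greatest convex minorant.

\subsection{Heuristic description of the model}
Let $\zeta$ be space-time white noise, $b=b(x,\rho)$ an interaction force and $\theta\ge0$ the strength of a harmonic trap. For $\eps>0$ consider
\begin{equation}\label{Brink}
\begin{aligned}
&\partial_t\rho+\partial_x(\rho u)=0,\\
&\rho u-\eps\,\partial_x(\rho\,\partial_xu)=-\theta\eps\,\partial_x\rho+\rho\,(b-\theta x)+\sqrt\rho\,\zeta .
\end{aligned}
\end{equation}
Without the second term on the left, this is the Dean--Kawasaki equation with $\beta=\theta\eps$. That term is a viscous stress. It turns Darcy's law into Brinkman's law; see \cite{DJK} for the deterministic limit between the two. The noise is not smoothed.

We give a meaning to \eqref{Brink} in the mass coordinate $q=F(x,t)=\int_{-\infty}^x\rho$. Let $W(q,t)$ be a Brownian sheet. We realize $\sqrt\rho\,\zeta$ as $\rho\,(\partial_q\partial_tW)(F,t)$, which has the same formal covariance. Let $X_t$ be the inverse of $F(\cdot,t)$ and put $R_t=\eps\rho_t\circ X_t$. For smooth solutions with smooth forcing we have $\partial_tX=u(X)$ and $\partial_tR=-\eps(\rho\,\partial_xu)(X)$. Integrating the second line of \eqref{Brink} up to $X_t(q)$ therefore gives
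\[
\partial_tY=\partial_tW-\theta Y+\int_0^qb(X,\rho)\,dq',\qquad Y_t(q):=\int_0^qX_t\,dq'+R_t(q).
\]
The noise is now additive. The remaining nonlinearity is the constraint $R\,\partial_qX=\eps$.

For $\eps=0$ this constraint says that $\int_0^qX$ is the convex minorant of $Y$. Each face of the minorant is a particle, whose mass is the length of the face and whose position is its slope. While a face persists, its slope diffuses at a rate equal to the inverse of its length. Two particles merge when their slopes agree. The height $R$ of $Y$ above the face is the compression stored inside the particle, and the particle breaks at a label where $R$ returns to zero.

Projection formulas of this kind are known in pressureless gas dynamics \cite{NS,BGSW,CSW}. The variable $R$ is an overdamped analogue of the adhesion potential, which Maury \cite{Mau} obtained from a vanishing lubrication limit; see also \cite{PW}. The new point is that the formula can be driven by white noise, and that its It\^o correction is $\Gamma$.

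\subsection{Rigorous statement of main results}
Write $L_p=L_p[0,1]$, let $L_p^\uparrow$ be the cone of nondecreasing functions in $L_p$, and let $\la\cdot,\cdot\ra$ be the usual pairing. Let $\C$ be the space of continuous functions on $[0,1]$ which vanish at $0$, with the uniform norm. Put $Ih(q)=\int_0^qh$.

Let $\Pp_1$ be the set of probability measures on $\R$ with a finite first moment, and let $g_\mu\in L_1^\uparrow$ be the quantile function of $\mu$. The Wasserstein distances are $d_p(\mu,\nu)=\|g_\mu-g_\nu\|_p$, $p=1,2$. We equip $\Pp_1$ with $d_1$ and allow $d_2=\infty$.

We regard $W_t=W(\cdot,t)$ as a process in $\C$. The symbol $\int\la h_s,dW_s\ra$ denotes the It\^o integral against the cylindrical Wiener process $\partial_qW$. Throughout, $\theta\ge0$, and $b:\R\times\Pp_1\to\R$ is bounded and satisfies
\[
|b(x,\mu)-b(y,\nu)|\le\tfrac L2\big(|x-y|+d_1(\mu,\nu)\big).
\]
We put $B(g_\mu)=b(g_\mu(\cdot),\mu)$.

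\begin{definition}\label{def}
Let $\eps\ge0$. An \emph{$\eps$-state} is a pair $(\mu,R)\in\Pp_1\times\C$ such that $R\ge0$, $R(1)=0$ and
\[
R\,\partial_qg_\mu=\eps\,dq\quad\text{as measures on }(0,1).
\]
A \emph{solution with viscosity $\eps$} is a continuous path of $\eps$-states $(\mu_t,R_t)$ such that $X_t=g_{\mu_t}$ and $Y_t=IX_t+R_t$ satisfy
\begin{equation}\label{Lag}
Y_t=Y_0+W_t+\int_0^t\big(IB(X_s)-\theta Y_s\big)\,ds .
\end{equation}
\end{definition}

For $\eps>0$, the $\eps$-states correspond exactly to the measures in $\Pp_1$ with a density $\rho\in C_0(\R)$, via $R=\eps\rho\circ g_\mu$ (Lemma~\ref{dens}). Thus \eqref{Lag} is an equation for the density alone, and it is our formulation of \eqref{Brink}. For $\eps=0$, the pair $(\mu,0)$ is a state for every $\mu\in\Pp_1$. We call the solution started there the \emph{inviscid solution from $\mu$}.

\begin{theorem}\label{main}
\begin{enumerate}[\rm i)]
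\item For every $\eps\ge0$, every initial $\eps$-state and every continuous path $W$, there is exactly one solution. It is a continuous, nonanticipating function of $(Y_0,W)$. For the Brownian sheet it is a Markov process.

\item Let $\mu_t$ be the inviscid solution from $\mu_0\in\Pp_1$. Let $\rho_t^\eps$ be solutions with viscosity $\eps>0$ and the same noise, such that $d_1(\rho_0^\eps,\mu_0)+\eps\|\rho_0^\eps\|_\infty\to0$. Then, for every realization of $W$ and every $T$,
\[
\sup_{t\le T}d_1(\rho_t^\eps,\mu_t)\to0\quad\text{as }\eps\to0 .
\]
If $\rho_0^\eps=\rho_0$ is a density of $\mu_0$ with finite Fisher information $J=\int(\rho_0')^2/\rho_0$, then
\[
d_2(\rho_t^\eps,\mu_t)\le e^{Lt}\big(\sqrt\eps+\eps\sqrt J\big).
\]

\item Every solution with $\eps=0$ satisfies $X_t=\partial_q\conv Y_t$, where $\conv$ denotes the greatest convex minorant. In particular, for $b=\theta=0$ the limit in {\rm ii)} is given by
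\begin{equation}\label{formula}
g_{\mu_t}=\partial_q\conv\big(Ig_{\mu_0}+W_t\big).
\end{equation}

\item Let $\eps=0$. For each $t>0$, almost surely $\supp\mu_t$ is locally finite. For every $f\in C_c^\infty(\R)$, almost surely for all $t$,
\begin{equation}\label{Ito}
\begin{aligned}
\int f\,d\mu_t={}&\int f\,d\mu_0+\frac12\int_0^t\sum_{x\in\supp\mu_s}f''(x)\,ds\\
&+\int_0^t\!\!\int f'(x)\big(b(x,\mu_s)-\theta x\big)\mu_s(dx)\,ds+\int_0^t\la f'(X_s),dW_s\ra .
\end{aligned}
\end{equation}
The last term has quadratic variation $\int_0^t\int(f')^2d\mu_s\,ds$. Hence $\mu$ solves \eqref{DK} with the additional force $b-\theta x$.
\end{enumerate}
\end{theorem}

The limit has the short-time behaviour and the reversibility which motivated \cite{KR24}. Below, $G$ is a standard Brownian path in $\C$ and $\Ent$ is the relative entropy. We write $\mu^Y$ for the measure with quantile function $\partial_q\conv Y$.

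\begin{theorem}\label{prop}
Let $\mu_t$ and $\nu_t$ be the inviscid solutions from $\mu_0,\nu_0\in\Pp_1$, with the same noise.
\begin{enumerate}[\rm i)]
\item For all $t>0$ we have $d_2(\mu_t,\nu_t)\le e^{Lt}d_2(\mu_0,\nu_0)$ and
\[
\Ent(\Law\nu_t\,|\Law\mu_t)\le\frac{(1+Lt)^2}{2t}\,d_2^2(\mu_0,\nu_0).
\]
\item For every Borel set $A\subset\Pp_1$,
\begin{align*}
-\tfrac12\inf_{A^\circ}d_2^2(\mu_0,\cdot)&\le\liminf_{t\to0}t\ln\p\{\mu_t\in A\}\\
&\le\limsup_{t\to0}t\ln\p\{\mu_t\in A\}\le-\tfrac12\inf_{\overline A}d_2^2(\mu_0,\cdot).
\end{align*}
\item Let $v_1,v_2\in C^2(\R)$ have bounded first and second derivatives, with $v_2$ even. Let $\theta>0$ and
\[
V(\mu)=\int v_1\,d\mu+\frac12\iint v_2(x-y)\,\mu(dx)\mu(dy),\qquad b=-\tfrac12(v_1'+v_2'*\mu).
\]
Then for $\eps=0$ the process $Y$ is reversible with respect to the finite measure $e^{-V(\mu^Y)}\gamma(dY)$, where $\gamma$ is the law of $G/\sqrt{2\theta}$.
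\end{enumerate}
\end{theorem}

Our last result concerns the CFWD itself. We recall its definition from \cite{KR24}. Fix a bounded nondecreasing c\`adl\`ag function $\xi$ on $[0,1]$, continuous at $1$. Let $Q^n=\{0=q_0<q_1<\dots<q_n=1\}$ and $m_i=q_i-q_{i-1}$. The measure $\Xi^\xi$ on $\Li$ is defined by
\begin{equation}\label{Xi}
\int\psi\,d\Xi^\xi=\sum_{n\ge1}\int_{Q^n}\prod_{i=1}^nm_i\int_{x_1<\dots<x_n}\psi\Big(\sum_{i=1}^nx_i\mathbf 1_{[q_{i-1},q_i)}\Big)dx\prod_{i=1}^{n-1}d\xi(q_i).
\end{equation}
Let $\pr_g$ be the orthogonal projection onto the space $L_2(g)$ of $\sigma(g)$-measurable functions, and put $\D F(g)=\pr_g\nabla F(g)$. Let $\FC$ be the linear span of the functions
\[
u\big(\la g,h_1\ra,\dots,\la g,h_k\ra\big)\varphi(\|g\|_2^2),\qquad u\in C_b^\infty,\quad\varphi\in C_c^\infty,\quad h_j\in L_2(\xi).
\]
By \cite[Section~5]{KR24}, the form $\frac12\int\|\D F\|_2^2\,d\Xi^\xi$ on $\FC$ is closable in $L_2(\Xi^\xi)$. The CFWD is the diffusion associated with its closure.

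For $g,\tilde g\in\Li$ we write $g\prec\tilde g$ if $Ig\ge I\tilde g$, with equality at $1$. This is the convex order of the corresponding measures.

\begin{theorem}\label{gap}
Let $\kappa>0$, and let $V:\Li\to\R$ be continuous and bounded on bounded sets. Assume that
\begin{equation}\label{hyp}
V_1(g):=V(g)-\tfrac\kappa2\|g\|_2^2+\la\xi,g\ra\quad\text{is convex and nondecreasing for }\prec .
\end{equation}
Then $e^{-V}\Xi^\xi$ is finite. Its normalization $\Xi_V$ satisfies
\begin{equation}\label{P}
\Var_{\Xi_V}F\le\frac1\kappa\int\|\D F\|_2^2\,d\Xi_V,\qquad F\in\FC,
\end{equation}
and
\begin{equation}\label{T}
\mathbf d^2(\Lambda,\Xi_V)\le\frac2\kappa\Ent(\Lambda\,|\,\Xi_V)
\end{equation}
for all probability measures $\Lambda$ on $\Li$, where $\mathbf d$ is the quadratic transport distance over $(\Li,\|\cdot\|_2)$. The form $\frac12\int\|\D F\|_2^2\,d\Xi_V$ is closable, and its closure has spectral gap at least $\kappa/2$. For $V=\frac\kappa2\|\cdot\|_2^2$ the gap equals $\kappa/2$, for every $\xi$.
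\end{theorem}

The functional $\la\xi,\cdot\ra$ is linear and nondecreasing for $\prec$. Hence \eqref{hyp} holds for every $\xi$ when
\[
V(g_\mu)=\int\Big(\frac\kappa2x^2+v_1(x)\Big)\mu(dx)+\iint v_2(x-y)\,\mu(dx)\mu(dy)
\]
with $v_1,v_2$ convex and of at most quadratic growth.

\begin{remark}\label{rem}
\begin{enumerate}[1)]
\item If $W$ is replaced by a smooth path, the solution with $\eps=0$ solves a continuity equation without any correction; see \eqref{smooth}. Since the solution is continuous in the noise, $\Gamma$ is the It\^o--Stratonovich correction.

\item Let $b=\theta=0$ and $\mu_0=\delta_0$. By \eqref{formula} and the description of the convex minorant in \cite{PU}, the measure $\mu_t$ has the law of $\sum_km_k\delta_{\gamma_k\sqrt{t/m_k}}$. Here $(m_k)$ is uniform stick-breaking and the $\gamma_k$ are independent standard Gaussians. The second moment is infinite, which is why we work in $\Pp_1$. In this example, the local finiteness of the support is a result of Groeneboom \cite{Gro}.

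\item For $\eps=0$ the Markov process is the pair $(\mu,R)$, and we do not claim that $\mu$ alone is Markov. By 2), the limit differs from the CFWD, whose quantile function stays in $L_2$. The conjecture of \cite{Kon} on weak uniqueness for the SDE of the CFWD is not settled here.
\end{enumerate}
\end{remark}

The \emph{structure of this work} is as follows. Section~\ref{s2} collects preliminaries. In Section~\ref{s3} we start from a finite system and construct a viscous version of the convex minorant. Section~\ref{s4} contains the construction of the process and the vanishing viscosity limit. Section~\ref{s5} identifies the equation solved by the limit. Theorems~\ref{prop} and~\ref{gap} are proved in Sections~\ref{s6} and~\ref{s7}.

\section{Preliminaries}\label{s2}

A \emph{cluster} of $X\in L_1^\uparrow$ is a maximal open interval on which $X$ is constant. The operator $\pr_X$ replaces a function by its average on each cluster and leaves it unchanged elsewhere. Thus $I\pr_Xh$ equals $Ih$ outside the clusters and is affine on each cluster.

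For $Y\in\C$, the function $\conv Y$ belongs to $\C$ and agrees with $Y$ at $0$ and $1$. It is affine on each component of $\{\conv Y<Y\}$. If $Y$ is piecewise linear, so is $\conv Y$, with nodes among those of $Y$.

If convex functions $U_k$ converge to $U$ in $\C$, then
\begin{equation}\label{cvx}
U_k'\to U'\ \text{ a.e.\ and in }L_1,\qquad U_k''\to U''\ \text{ vaguely on }(0,1).
\end{equation}
The convergence in $L_1$ follows from Scheff\'e's lemma and the identity $\|U'\|_1=U(1)-2\min U$.

The assumptions on $b$ give $\|B(X)-B(\tilde X)\|_p\le L\|X-\tilde X\|_p$ for $p=1,2$. Since $b$ is bounded, $B$ is also continuous from $L_1^\uparrow$ to $L_2$.

\begin{lemma}\label{dens}
Let $\eps>0$ and $\mu\in\Pp_1$. The pair $(\mu,R)$ is an $\eps$-state if and only if $\mu$ has a density $\rho\in C_0(\R)$ and $R=\eps\rho\circ g_\mu$.
\end{lemma}

\begin{proof}
Let $X=g_\mu$ and let $F$ be the distribution function of $\mu$. On $(0,1)$, the measure $\partial_qX$ is the image of Lebesgue measure under $F$.

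Suppose that $\mu$ has a density $\rho\in C_0(\R)$. Then $F$ maps $[-\infty,\infty]$ continuously onto $[0,1]$, and $\rho$ vanishes on every fibre of $F$ which is not a single point. Hence $\rho=r\circ F$, where $r=\rho\circ X$ is continuous and $r(0)=r(1)=0$. For $\varphi\in C_c(0,1)$,
\[
\int\varphi\,r\,\partial_qX=\int\varphi(F)\rho\,dx=\int\varphi\,dq .
\]

Conversely, suppose that $r=R/\eps$ satisfies $r\,\partial_qX=dq$. Then $X$ is strictly increasing, so $F$ is continuous. Moreover, $r$ vanishes at $0$, at $1$ and at the jumps of $X$. Thus $\rho=r\circ F$ belongs to $C_0(\R)$ and vanishes on every interval where $F$ is constant. The image of $\rho\,dx$ under $F$ is $dq$. Therefore
\[
\int_{-\infty}^x\rho=\int_{\{F\le F(x)\}}\rho=F(x),
\]
and $\rho\circ X=r$.
\end{proof}

\section{Finite system and the viscous convex minorant}\label{s3}

\subsection{Finite system}
Let $H_n\subset L_2$ be the space of functions which are constant on each interval $[\frac{i-1}n,\frac in)$. We denote the values of $x\in H_n$ by $x_1,\dots,x_n$. For $Y\in\C$, let $Y^n$ be its piecewise linear interpolation at the points $j/n$. The bound by $\eps$ in the next lemma is the usual duality gap of a logarithmic barrier \cite[Section~11.2]{BV}.

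\begin{lemma}\label{fin}
For $\eps\ge0$ and $y\in H_n$ there is a nondecreasing $x=x(y,\eps)\in H_n$ such that $r_j=I(y-x)(j/n)$ and $z_j=x_{j+1}-x_j$ satisfy
\[
r_n=0,\qquad r_j\ge0,\qquad r_jz_j=\eps/n\quad(1\le j<n).
\]
Moreover,
\[
\|x(y,\eps)-x(\tilde y,\eps)\|_2\le\|y-\tilde y\|_2,\qquad\|x(y,\eps)-x(y,0)\|_2^2\le\eps .
\]
\end{lemma}

\begin{proof}
For $\eps=0$ take $x=(\conv Iy)'$. For $\eps>0$ let $x$ minimize
\[
\frac12\|x-y\|_2^2-\frac\eps n\sum_{j=1}^{n-1}\ln(x_{j+1}-x_j)
\]
over strictly increasing $x$. This function is strictly convex and tends to $+\infty$ at the boundary and at infinity. Summing the first $j$ Euler--Lagrange equations gives $r_j=\eps/(nz_j)$ for $j<n$, and $r_n=0$.

Consider two solutions, with data $(y,\eps)$ and $(\tilde y,\tilde\eps)$. Summation by parts gives
\[
\|x-\tilde x\|_2^2=\la x-\tilde x,y-\tilde y\ra+\sum_{j=1}^{n-1}(z_j-\tilde z_j)(r_j-\tilde r_j).
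\]
If $\tilde\eps=\eps$, every term of the sum is nonpositive. If $\tilde\eps=0$, every term is at most $z_jr_j=\eps/n$. Both estimates follow.
\end{proof}

\subsection{Passage to the continuum}

\begin{proposition}\label{Pi}
For $\eps\ge0$ and $Y\in\C$ there is exactly one $\eps$-state $(\mu,R)$ with $Y=Ig_\mu+R$. Put $\Pi_\eps Y=g_\mu$. Then $\Pi_0Y=(\conv Y)'$, the map $\Pi_\eps:\C\to L_1$ is continuous, and
\begin{equation}\label{est}
\|\Pi_\eps(Y+Ih)-\Pi_\eps Y\|_2\le\|h\|_2,\qquad\|\Pi_\eps Y-\Pi_0Y\|_2\le\sqrt\eps .
\end{equation}
\end{proposition}

\begin{proof}
We look for a convex function $U\in\C$ such that $R=Y-U\ge0$, $R(1)=0$ and $RU''=\eps\,dq$.

\emph{Step I: uniqueness.} Let $U$ and $\tilde U$ be solutions for $Y$ and $\tilde Y$, and put $\delta=\|Y-\tilde Y\|_\infty$. Suppose that $\{U-\tilde U>\delta\}$ is nonempty, and take one of its components. It is an open interval, and $U-\tilde U=\delta$ at its endpoints. On this interval $0\le R<\tilde R$, so
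\[
\tilde U''=(R/\tilde R)\,U''\le U''.
\]
Hence $U-\tilde U$ is convex there, and is therefore at most $\delta$. This is a contradiction. By symmetry,
\begin{equation}\label{sup}
\|U-\tilde U\|_\infty\le\|Y-\tilde Y\|_\infty .
\end{equation}
This proves uniqueness. Together with \eqref{cvx}, it gives the continuity of $\Pi_\eps$ once existence is known.

\emph{Step II: existence.} For $\eps=0$, the function $U=\conv Y$ is a solution. For $\eps>0$ put $U_n=Ix((Y^n)',\eps)$. By Lemma~\ref{fin}, the derivative of $U_n-\conv Y^n$ is bounded in $L_2$. By \eqref{sup}, $\conv Y^n\to\conv Y$ in $\C$. Hence $(U_n)$ is relatively compact in $\C$. We have
\[
(Y^n-U_n)\,U_n''=\frac\eps n\sum_{j=1}^{n-1}\delta_{j/n}.
\]
By \eqref{cvx}, every limit point is a solution. By Step~I the whole sequence converges, and so do the derivatives almost everywhere. Since $\|((Ih)^n)'\|_2\le\|h\|_2$, the estimates \eqref{est} follow from Lemma~\ref{fin} and Fatou's lemma.
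\end{proof}

\section{Construction of the process and the vanishing viscosity limit}\label{s4}

By Proposition~\ref{Pi}, a solution is the same as a continuous path $Y$ in $\C$ which satisfies \eqref{Lag} with $X_s=\Pi_\eps Y_s$. In particular, Theorem~\ref{main} iii) holds.

\begin{proof}[Proof of Theorem~\ref{main} {\rm i)}]
The solution of \eqref{Lag} for $b=0$ is
\[
Z_t=e^{-\theta t}Y_0+W_t-\theta\int_0^te^{-\theta(t-s)}W_s\,ds .
\]
By variation of constants, $Y$ solves \eqref{Lag} if and only if $Y=Z+IA$, where
\begin{equation}\label{A}
A_t=\int_0^te^{-\theta(t-s)}B\big(\Pi_\eps(Z_s+IA_s)\big)\,ds .
\end{equation}
This is an ordinary differential equation in $L_2$. Its nonlinearity is continuous in $s$, and it is $L$-Lipschitz in $A$ by \eqref{est}. Hence it has a unique global solution, which is nonanticipating.

Let $(Y_0^k,W^k)\to(Y_0,W)$ locally uniformly. Then $Z^k\to Z$, and
\begin{align*}
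\|A_t^k-A_t\|_2\le{}&L\int_0^t\|A_s^k-A_s\|_2\,ds\\
&+\int_0^t\big\|B(\Pi_\eps(Z_s^k+IA_s))-B(\Pi_\eps(Z_s+IA_s))\big\|_2\,ds .
\end{align*}
The last integral tends to zero by dominated convergence. Gronwall's lemma gives $Y^k\to Y$ locally uniformly. The same holds for $\Pi_\eps Y^k$ in $L_1$, by the continuity of $\Pi_\eps$. The Markov property follows from uniqueness and the independence of the increments of $W$.
\end{proof}

\begin{lemma}\label{stab}
Let $Y$ and $\tilde Y$ be solutions with the same noise and with viscosities $\eps$ and $\tilde\eps\in\{\eps,0\}$. Suppose that $Y_0-\tilde Y_0=Ih$ with $h\in L_2$. Then
\[
\|X_t-\tilde X_t\|_2\le e^{Lt}\big(\|h\|_2+\sqrt{\eps-\tilde\eps}\,\big).
\]
\end{lemma}

\begin{proof}
We have $Y_t-\tilde Y_t=I(e^{-\theta t}h+A_t-\tilde A_t)$. By \eqref{est} and \eqref{A},
\[
\|X_t-\tilde X_t\|_2\le\sqrt{\eps-\tilde\eps}+\|h\|_2+L\int_0^t\|X_s-\tilde X_s\|_2\,ds .
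\]
The left-hand side is locally bounded because $b$ is bounded, so Gronwall's lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} {\rm ii)}]
Let $Y_0^\eps$ correspond to $\rho_0^\eps$. Then
\[
\|Y_0^\eps-Ig_{\mu_0}\|_\infty\le d_1(\rho_0^\eps,\mu_0)+\eps\|\rho_0^\eps\|_\infty\to0 .
\]
By part i), the solution with viscosity $0$ started from $Y_0^\eps$ converges to $\mu$. By Lemma~\ref{stab} with $h=0$, its $d_2$-distance from $\rho_t^\eps$ is at most $e^{Lt}\sqrt\eps$. This proves the first claim.

If $\rho_0$ has finite Fisher information, then $\rho_0\in C_0(\R)$ and $\rho_0\circ g_{\mu_0}=I\big((\rho_0'/\rho_0)\circ g_{\mu_0}\big)$. Hence $Y_0^\eps-Ig_{\mu_0}=Ih$ with $\|h\|_2=\eps\sqrt J$. Lemma~\ref{stab} gives the second claim.
\end{proof}

\section{Evolution of the empirical mass process}\label{s5}

From now on $\eps=0$ and $\Pi=\Pi_0$. In this section, $f\in C^2(\R)$ is convex and $f''$ has compact support. Every function in $C_c^\infty(\R)$ is a difference of two such functions. We put
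\[
\Phi(Y)=\int f\,d\mu^Y,\qquad Y\in\C .
\]

\subsection{First and second derivatives}

\begin{lemma}\label{Phi}
The function $\Phi$ is convex, Lipschitz and G\^ateaux differentiable on $\C$. The map $(Y,H)\mapsto\Phi'(Y)[H]$ is continuous. With $X=\Pi Y$,
\[
\Phi'(Y)[Ih]=\la f'(X),h\ra\quad(h\in L_1),\qquad\Phi'(Y)[Y]=\la f'(X),X\ra .
\]
\end{lemma}

\begin{proof}
Write $f(u)=a_0+a_1u+\int(u-x)^+f''(x)\,dx$. The functions $Y$ and $IX=\conv Y$ have the same affine minorants. Hence
\[
\int_0^1(X-x)^+dq=\max_q\int_q^1(X-x)\,dq'=\max_q\big[Y(1)-Y(q)-x(1-q)\big],
\]
and therefore
\[
\Phi(Y)=a_0+a_1Y(1)+\int f''(x)\max_q\big[Y(1)-Y(q)-x(1-q)\big]\,dx .
\]
This function of $Y$ is convex and Lipschitz.

Let $F$ be the distribution function of $\mu^Y$, and suppose that $x$ is not an atom of $\mu^Y$. Then the maximum is attained only at $q=F(x)$, and $Y=\conv Y$ at that point. A maximum with a unique maximizer is G\^ateaux differentiable. By dominated convergence,
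\[
\Phi'(Y)[H]=a_1H(1)+\int f''(x)\big(H(1)-H(F(x))\big)\,dx .
\]
If $Y_k\to Y$, the distribution functions converge almost everywhere, which gives the continuity. Fubini's theorem gives the formula for $H=Ih$. Finally, $\Phi'(Y)[Y]=\Phi'(Y)[IX]$, because $Y=IX$ at $1$ and at $F(x)$ for almost every $x$.
\end{proof}

In particular, suppose that $W_t$ is replaced by $\int_0^tI\dot w_s\,ds$ with $\dot w$ continuous in $L_2$. Then
\begin{equation}\label{smooth}
\frac d{dt}\int f\,d\mu_t=\big\la f'(X_t),\ \dot w_t+B(X_t)-\theta X_t\big\ra .
\end{equation}
This is the continuity equation in which each particle moves with the average force acting on it.

The next lemma is a version of the description of the velocity of sticky particles in \cite{CSW}.

\begin{lemma}\label{der}
Let $Y\in\C$, $h\in L_2$ and $X_s=\Pi(Y+sIh)$. The curve $s\mapsto X_s-X_0$ is Lipschitz in $L_2$, and its derivative is $\pr_{X_s}h$ for almost every $s$.
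\end{lemma}

\begin{proof}
The curve is Lipschitz by \eqref{est}, and hence differentiable almost everywhere. Consider a point of differentiability, which we may take to be $s=0$. Let $k$ be the derivative.

On a cluster of $X_0$, the quotient $(X_s-X_0)/s$ is nondecreasing for $s>0$ and nonincreasing for $s<0$. Hence $k$ is constant on each cluster.

If $q$ lies in no cluster, then $IX_0(q)=Y(q)$. The nonnegative function $s\mapsto Y(q)+sIh(q)-IX_s(q)$ therefore vanishes at $s=0$, and so does its derivative. Thus $Ik(q)=Ih(q)$. These two properties say that $k=\pr_{X_0}h$.
\end{proof}

Let $(e_k)$ be the Haar basis of $L_2$. For $X=\Pi Y$ define
\[
N(Y)=\sum_k\big\la f''(X)\pr_Xe_k,e_k\big\ra\in[0,\infty].
\]
All terms are nonnegative, because multiplication by $f''(X)$ commutes with $\pr_X$. The range of $\pr_X$ is isometric to $L_2(\mu^Y)$, so $N(Y)$ is the trace of multiplication by $f''$ on $L_2(\mu^Y)$. This has two consequences.
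\begin{itemize}
\item If $N(Y)<\infty$ and $f''\ge1$ on an interval, then the restriction of $\mu^Y$ to this interval consists of finitely many atoms.
\item If $\supp\mu^Y$ is locally finite, then $N(Y)=\sum_{x\in\supp\mu^Y}f''(x)$.
\end{itemize}

\begin{lemma}\label{ibp}
For $Y\in\C$ and $\sigma>0$,
\[
\E\,\Phi'(Y+\sigma G)[G]=\sigma\,\E N(Y+\sigma G)<\infty .
\]
In particular, the support of $\mu^{Y+\sigma G}$ is almost surely locally finite.
\end{lemma}

\begin{proof}
Write $G=\sum_k\gamma_kIe_k$ with independent standard Gaussians $\gamma_k$. The series converges in $L_1(\Omega;\C)$. Put $X=\Pi(Y+\sigma G)$. By Lemma~\ref{Phi},
\[
\E\,\Phi'(Y+\sigma G)[G]=\sum_k\E\big[\gamma_k\la f'(X),e_k\ra\big],
\]
and the left-hand side is finite.

Fix $k$ and condition on the other coordinates. By Lemma~\ref{der}, the function $\gamma_k\mapsto\la f'(X),e_k\ra$ is Lipschitz, with derivative $\sigma\la f''(X)\pr_Xe_k,e_k\ra$ almost everywhere. The chain rule is valid because $f''$ is bounded and continuous. Gaussian integration by parts in $\gamma_k$, followed by monotone convergence in the sum over $k$, proves the identity. For the last claim, choose $f$ with $f''\ge1$ on an arbitrarily large interval.
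\end{proof}

\subsection{It\^o's formula}

\begin{proof}[Proof of Theorem~\ref{main} {\rm iv)}]
In Steps I and II we assume that $b=0$.

\emph{Step I: the compensator.} The random element $Y_t$ has the law of $e^{-\theta t}Y_0+\sigma_tG$, where $\sigma_t^2=\int_0^te^{-2\theta s}ds$. Note that $(\dot\sigma_t+\theta\sigma_t)\sigma_t=\frac12$. Lemma~\ref{ibp} shows that $\supp\mu_t$ is almost surely locally finite for each $t>0$.

For $t>0$, put $Y^*_t=e^{-\theta t}Y_0+\sigma_tG$. Then $\dot Y^*_t=-\theta Y^*_t+(\dot\sigma_t+\theta\sigma_t)G$. Lemmas~\ref{Phi} and~\ref{ibp} give
\[
\frac d{dt}\E\,\Phi(Y_t)=-\theta\,\E\la f'(X_t),X_t\ra+\frac12\E N(Y_t).
\]
We integrate over $[t_0,t]$ and let $t_0\downarrow0$. This is justified because $N\ge0$ and $|\la f'(X_t),X_t\ra|\le C\|Y_t\|_\infty$. The resulting identity holds for every starting point in $\C$. By the Markov property,
\begin{equation}\label{mart}
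\Phi(Y_t)-\int_0^t\Big(\frac12N(Y_s)-\theta\la f'(X_s),X_s\ra\Big)ds
\end{equation}
is a continuous martingale.

\emph{Step II: the martingale part.} By the convexity of $\Phi$, for $t<t'$,
\[
\Phi(Y_{t'})-\Phi(Y_t)\ge\Phi'(Y_t)[W_{t'}-W_t]-\theta\int_t^{t'}\Phi'(Y_t)[Y_s]\,ds .
\]
Expanding $W_{t'}-W_t$ in the functions $Ie_k$ shows that the first term on the right is $\int_t^{t'}\la f'(X_t),dW_s\ra$. We sum these inequalities over a partition and let its mesh tend to zero. The process $f'(X_t)$ is bounded and continuous in $L_2$, and $\Phi'$ is continuous. It follows that the continuous process
\[
K_t=\Phi(Y_t)-\Phi(Y_0)-\int_0^t\la f'(X_s),dW_s\ra+\theta\int_0^t\la f'(X_s),X_s\ra\,ds
\]
is nondecreasing. By \eqref{mart}, $K_t-\frac12\int_0^tN(Y_s)\,ds$ is a continuous martingale. It has finite variation and starts at zero, so it vanishes. This is \eqref{Ito} for $b=0$.

\emph{Step III: the drift.} For general $b$ put $\tilde W_t=W_t+\int_0^tIB(X_s)\,ds$. Since $b$ is bounded, Girsanov's theorem gives an equivalent measure under which $\tilde W$ is a Brownian sheet on $[0,T]$. The process $Y$ solves \eqref{Lag} with $b=0$ and noise $\tilde W$. Hence the almost sure statements of Steps I and II hold for $Y$ and $\tilde W$. Substituting the definition of $\tilde W$ gives \eqref{Ito}.
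\end{proof}

\section{Smoothing, Varadhan's formula and reversibility}\label{s6}

\begin{proof}[Proof of Theorem~\ref{prop} {\rm i)}]
We may assume that $h=g_{\mu_0}-g_{\nu_0}\in L_2$. The first inequality is Lemma~\ref{stab}. For the second we use coupling by change of measure, as in \cite{ATW}.

Let $\tilde Y$ be the solution from $\nu_0$, and put
\[
\bar Y_s=\tilde Y_s+(1-s/t)e^{-\theta s}Ih,\qquad s\le t .
\]
Then $\bar Y_0=Ig_{\mu_0}$ and $\bar Y_t=\tilde Y_t$. Moreover, $\bar Y$ solves \eqref{Lag} with the noise $W+\int_0^\cdot Iu_s\,ds$, where
\[
u_s=B(\Pi\tilde Y_s)-B(\Pi\bar Y_s)-t^{-1}e^{-\theta s}h .
\]
By \eqref{est}, $\|u_s\|_2\le(L+t^{-1})\|h\|_2$. Let $\mathbb Q$ be the Girsanov measure under which this noise is a Brownian sheet. Under $\mathbb Q$ the measure $\nu_t$ has the law which $\mu_t$ has under $\p$. Therefore
\[
\Ent(\Law\nu_t\,|\Law\mu_t)\le\Ent(\p\,|\,\mathbb Q)=\frac12\E\int_0^t\|u_s\|_2^2\,ds\le\frac{(1+Lt)^2}{2t}\|h\|_2^2 .\qedhere
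\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{prop} {\rm ii)}]
Let $g=g_{\mu_0}$. By \eqref{A}, the uniform distance between $Y_t$ and $Ig+\int_0^te^{-\theta(t-s)}dW_s$ is at most $Ct$, with a deterministic constant $C$. The stochastic integral has the law of $\sigma_tG$, and $\sigma_t^2/t\to1$.

We use Schilder's theorem, exponential equivalence and the contraction principle \cite[Theorems 5.2.3, 4.2.13 and 4.2.1]{DZ}. Since $\Pi$ is continuous, they show that $\mu_t$ satisfies the large deviation principle in $\Pp_1$ with rate function
\[
\nu\mapsto\inf\big\{\tfrac12\|h\|_2^2:\ h\in L_2,\ \Pi(Ig+Ih)=g_\nu\big\}.
\]
We have $\Pi(Ig)=g$, so by \eqref{est} every admissible $h$ satisfies $\|h\|_2\ge\|g_\nu-g\|_2$. If the right-hand side is finite, then $h=g_\nu-g$ is admissible. Hence the rate function is $\frac12d_2^2(\mu_0,\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{prop} {\rm iii)}]
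We have $|V(\mu^Y)|\le C(1+\|Y\|_\infty)$, so the measure is finite.

For $y\in H_n$ put $\pi y=\Pi(Iy)\in H_n$ and $V_n(y)=V(\mu^{Iy})$. The gradient of $V$, as a function of the quantile function, is $-2B$. By Lemma~\ref{der}, for almost every $y$,
\[
\nabla V_n(y)=-2\pr_{\pi y}B(\pi y)=-2B(\pi y).
\]
The right-hand side is Lipschitz in $y$, so $V_n$ is of class $C^{1,1}$. Consequently, the diffusion
\[
dy_t=d(W_t^n)'-\theta y_t\,dt-\tfrac12\nabla V_n(y_t)\,dt
\]
in $H_n$ is reversible with respect to $e^{-\theta\|y\|_2^2-V_n(y)}dy$. Here $(W^n_t)'$ is a standard Brownian motion in $H_n$.

The process $Iy_t$ is the solution of \eqref{Lag} with initial value $Iy_0$ and noise $W^n$. Let $Y_0$ have law $\gamma$ and be independent of $W$, and take $y_0=(Y_0^n)'$. The law of $y_0$ is proportional to $e^{-\theta\|y\|_2^2}dy$. Thus, for $\varphi_1,\varphi_2\in C_b(\C)$, the expression
\[
\E\big[\varphi_1(Iy_0)\,\varphi_2(Iy_t)\,e^{-V_n(y_0)}\big]
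\]
is symmetric in $\varphi_1$ and $\varphi_2$. As $n\to\infty$, we have $Iy_t\to Y_t$ by Theorem~\ref{main} i). Since $\|Y_0^n\|_\infty\le\|Y_0\|_\infty$, dominated convergence shows that the expression tends to $\E[\varphi_1(Y_0)\varphi_2(Y_t)e^{-V(\mu^{Y_0})}]$. This limit is therefore symmetric.
\end{proof}

\section{Hidden log-concavity of the measure $\Xi$}\label{s7}

The continuous convex function $V_1$ has a continuous affine minorant, so $V(g)\ge\frac\kappa4\|g\|_2^2-C$. Hence, for $q\in Q^n$,
\begin{equation}\label{bound}
\prod_{i=1}^nm_i\int_{x_1<\dots<x_n}e^{-V}dx\le e^C\Big(\frac{4\pi}\kappa\Big)^{n/2}\prod_{i=1}^n\sqrt{m_i}.
\end{equation}
The product measure in \eqref{Xi} gives $Q^n$ a mass of at most $(\xi(1)-\xi(0))^{n-1}/(n-1)!$. Thus $e^{-V}\Xi^\xi$ is finite. The same estimate with a smaller $\kappa$ shows that $\|g\|_2$ has all moments under $\Xi_V$.

\subsection{The finite particle system}
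In this subsection, $\xi$ is a step function with jumps $\Delta_j>0$ at points $a_1<\dots<a_{n-1}$ of $(0,1)$, and $a_n=1$. We use \eqref{hyp} only on the cone $K=L_2(\xi)\cap\Li$.

For $y\in L_2(\xi)$ put $\pi y=\Pi(Iy)\in K$, $P(y)=\pr_{\pi y}$ and $r_j=I(y-\pi y)(a_j)\ge0$. Define
\[
\Psi(y)=V(\pi y)+\la\xi,\pi y-y\ra .
\]
The next proof uses the decomposition into faces and normal cones which underlies the Steiner formula for polyhedral cones; see, e.g., \cite{MT}.

\begin{lemma}\label{lift}
The image of $e^{-\Psi(y)}dy$ under $\pi$ is a constant multiple of $e^{-V}\Xi^\xi$.
\end{lemma}

\begin{proof}
We use $Iy(a_1),\dots,Iy(a_n)$ as coordinates on $L_2(\xi)$. For $S\subset\{1,\dots,n-1\}$, let $C_S$ be the set of all $y$ such that $\pi y$ jumps exactly at the points $a_j$, $j\in S$.

This set is parametrized by the values $x_1<\dots<x_p$ of $\pi y$ on its clusters and by the numbers $r_j\ge0$, $j\notin S$. If the clusters have lengths $m_1,\dots,m_p$, then Lebesgue measure becomes $m_1\cdots m_p\,dx\,dr$, because the change of variables is triangular. Summation by parts gives
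\[
\la\xi,\pi y-y\ra=\sum_{j\notin S}\Delta_jr_j .
\]
Integration over $r$ therefore produces the factor
\[
\prod_{j\notin S}\Delta_j^{-1}=\prod_{j\in S}\Delta_j\Big/\prod_{j<n}\Delta_j .
\]
The denominator does not depend on $S$. Summing over $S$ gives \eqref{Xi}, up to this constant.
\end{proof}

\begin{lemma}\label{convex}
For $s\in[0,1]$ and $y_s=(1-s)y_0+sy_1$,
\begin{equation}\label{three}
\Psi(y_s)\le(1-s)\Psi(y_0)+s\Psi(y_1)-\frac\kappa2s(1-s)\|\pi y_0-\pi y_1\|_2^2 .
\end{equation}
Moreover, $\nabla^2\Psi\ge\kappa P$ in the sense of distributions.
\end{lemma}

\begin{proof}
Put $\Theta(y)=\frac12\|\pi y\|_2^2$, so that $\Psi(y)=\kappa\Theta(y)+V_1(\pi y)-\la\xi,y\ra$.

The function $(1-s)I\pi y_0+sI\pi y_1$ is a convex minorant of $Iy_s$, with the same value at $1$. Hence $\pi y_s\prec(1-s)\pi y_0+s\pi y_1$. By \eqref{hyp}, the function $V_1\circ\pi$ is convex.

For $x\in K$, summation by parts gives $\la x,y-\pi y\ra\le0$, with equality if $x=\pi y$. Therefore
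\[
\Theta(y)\ge\la x,y\ra-\tfrac12\|x\|_2^2+\tfrac12\|x-\pi y\|_2^2,
\]
again with equality if $x=\pi y$. Take $x=\pi y_s$ and average over $y=y_0,y_1$ with weights $1-s$ and $s$. Since
\[
(1-s)\|x-\pi y_0\|_2^2+s\|x-\pi y_1\|_2^2\ge s(1-s)\|\pi y_0-\pi y_1\|_2^2,
\]
this proves \eqref{three}.

On each of the finitely many polyhedral sets $C_S$, the projection $P$ is constant and $\pi y=Py$. Thus $\nabla\Theta=\pi$, which is Lipschitz, and $\nabla^2\Theta=P$. This proves the last claim.
\end{proof}

For a bounded continuous function $\varphi$ on $\Li$ put
\[
Q\varphi(g)=\inf_{\tilde g\in\Li}\Big\{\varphi(\tilde g)+\frac\kappa2\|g-\tilde g\|_2^2\Big\}.
\]
This function is again bounded and continuous.

\begin{proposition}\label{fd}
If $\xi$ is a step function, then \eqref{P} holds for every bounded $F\in C^1(L_2)$ with bounded gradient. Moreover, for every $\varphi\in C_b(\Li)$,
\begin{equation}\label{dual}
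\int e^{Q\varphi}\,d\Xi_V\le\exp\int\varphi\,d\Xi_V .
\end{equation}
\end{proposition}

\begin{proof}
Put $f=F\circ\pi$. Almost everywhere, $\nabla f=(\D F)\circ\pi=P\nabla f$. Let $\eta_\delta$ be an even mollifier, and put
\[
f_\delta=f*\eta_\delta,\qquad\Psi_\delta=\Psi*\eta_\delta+\frac\delta2\|\cdot\|_2^2 .
\]
By Lemma~\ref{convex}, $\nabla^2\Psi_\delta\ge\kappa P*\eta_\delta+\delta$. For every vector $u$, the Cauchy--Schwarz inequality gives
\[
\la u,\nabla f_\delta\ra^2=\big(\la Pu,\nabla f\ra*\eta_\delta\big)^2\le\big\la u,(P*\eta_\delta)u\big\ra\,\big(\|\nabla f\|_2^2*\eta_\delta\big).
\]
Hence
\[
\big\la(\nabla^2\Psi_\delta)^{-1}\nabla f_\delta,\nabla f_\delta\big\ra\le\kappa^{-1}\|\nabla f\|_2^2*\eta_\delta .
\]
By the Brascamp--Lieb inequality \cite{BL}, the variance of $f_\delta$ under the probability measure proportional to $e^{-\Psi_\delta}dy$ is at most the mean of the left-hand side. Jensen's inequality gives $\Psi_\delta\ge\Psi$, so we can let $\delta\to0$ by dominated convergence. Lemma~\ref{lift} then yields \eqref{P}.

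For \eqref{dual} we follow Bobkov and Ledoux \cite{BoL}. Add a constant to $\Psi$ so that $\int e^{-\Psi}dy=1$. By \eqref{three} and the definition of $Q$,
\[
\Big(e^{-s\varphi(\pi y_0)-\Psi(y_0)}\Big)^{1-s}\Big(e^{(1-s)Q\varphi(\pi y_1)-\Psi(y_1)}\Big)^s\le e^{-\Psi(y_s)} .
\]
The Pr\'ekopa--Leindler inequality and Lemma~\ref{lift} give
\[
\Big(\int e^{-s\varphi}\,d\Xi_V\Big)^{(1-s)/s}\int e^{(1-s)Q\varphi}\,d\Xi_V\le1 .
\]
Letting $s\downarrow0$ proves \eqref{dual}.
\end{proof}

\subsection{General interaction potentials}

\begin{proof}[Proof of Theorem~\ref{gap}]
\emph{Step I: approximation.} Let $\xi_k$ be the orthogonal projection of $\xi$ onto $H_k$. It is nondecreasing, and $\la\xi_k,g\ra=\la\xi,g\ra$ for $g\in L_2(\xi_k)$. Hence Proposition~\ref{fd} applies to $\xi_k$. The measures $d\xi_k$ converge weakly to $d\xi$ on $[0,1]$, and their masses are at most $\xi(1)-\xi(0)$.

Let $\psi$ be bounded. Suppose that for each $n$ its value at $\sum x_i\mathbf 1_{[q_{i-1},q_i)}$ is continuous in $q\in Q^n$ and $x_1<\dots<x_n$. Define
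\[
J_n(q)=\prod_{i=1}^nm_i\int_{x_1<\dots<x_n}\psi\,e^{-V}dx,\qquad q\in Q^n,
\]
and $J_n=0$ on the rest of $[0,1]^{n-1}$. The function $J_n$ is continuous on $Q^n$ by dominated convergence. By \eqref{bound}, it tends to zero at the boundary of $Q^n$. Thus each term of \eqref{Xi} converges as $k\to\infty$. The series is uniformly summable by \eqref{bound} and the factorial bound which follows it. We conclude that
\[
\int\psi\,e^{-V}d\Xi^{\xi_k}\to\int\psi\,e^{-V}d\Xi^\xi .
\]
This applies to all bounded continuous functions. It also applies to
\[
\|\D F(g)\|_2^2=\sum_{i=1}^nm_i^{-1}\big\la\nabla F(g),\mathbf 1_{[q_{i-1},q_i)}\big\ra^2,\qquad F\in\FC .
\]
Hence \eqref{P} and \eqref{dual} hold for $\xi$. By the variational formula for the entropy, \eqref{dual} implies
\[
\int Q\varphi\,d\Lambda-\int\varphi\,d\Xi_V\le\Ent(\Lambda\,|\,\Xi_V).
\]
Taking the supremum over $\varphi$ and using Kantorovich duality gives \eqref{T}.

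\emph{Step II: the Dirichlet form.} Suppose that $F_k\in\FC$, $F_k\to0$ and $\D F_k\to\eta$ in $L_2(\Xi_V)$. Let $\chi(g)=\varphi(\|g\|_2^2)$ with $\varphi\in C_c^\infty(\R)$. Since $V$ is bounded on balls, $\chi F_k\to0$ and $\D(\chi F_k)\to\chi\eta$ in $L_2(\Xi^\xi)$. The closability result of \cite{KR24} gives $\chi\eta=0$. As $\varphi$ is arbitrary, $\eta=0$, and the form is closable.

Take $\varphi=1$ near $0$ and use the cutoffs $\varphi(\|g\|_2^2/r^2)$ with $r\to\infty$. Since $\Xi_V$ has all moments, the constants and the centre of mass $\la g,1\ra$ belong to the domain of the closure. Inequality \eqref{P} extends to this domain. It says that the spectral gap is at least $\kappa/2$.

Finally, let $V=\frac\kappa2\|\cdot\|_2^2$. The measure $\Xi^\xi$ is invariant under the addition of constants, and
\[
\|g\|_2^2=\la g,1\ra^2+\|g-\la g,1\ra\|_2^2 .
\]
Hence $F(g)=\la g,1\ra$ is Gaussian with variance $1/\kappa$ under $\Xi_V$. Since $\D F=1$, equality holds in \eqref{P} for this function, and the gap equals $\kappa/2$.
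\end{proof}

\end{document}
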